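# Explicit repeat-accumulate-accumulate codes and optimal shallow encoders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, in deterministic polynomial time, interleavers for which the repeat-accumulate-accumulate (RAA) code is asymptotically good. The codes have constant rate and relative distance $1/2-\varepsilon$, and they correct a $1/4-\varepsilon$ fraction of adversarial errors in linear time. The same method gives explicit good codes whose encoding circuits have the optimal number of wires at every fixed depth $d\ge4$, and linear size at inverse-Ackermann depth. The starting point is Thorup's random-threshold distinguisher, viewed as an accumulator code.

## 1. Introduction

### RAA codes

An RAA code repeats each of its $n$ message symbols $Q$ times, permutes, takes prefix sums, permutes again, and takes prefix sums again. Its rate is $1/Q$. The two permutations are called *interleavers*.

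Codes with one accumulator [DJM] are never asymptotically good [BMS]. With two accumulators and random interleavers they are good with high probability [Pfi, BMS]; see [Zha] for a recent account.

Guruswami and Machmouchi [GM] posed the problem of constructing a good RAA code explicitly in 2008. For a variant with $Q=2$, they made the first interleaver explicit and left the second random. Brehm and Resch [BR] identify this as the only known result in this direction. They ask for explicit codes of nontrivial distance, allowing more than two accumulators.

Our codes work over every abelian group $G$. For this we let an interleaver also change signs. Over $\mathbb F_2$ the signs disappear, and the definition is exactly the standard one.

**Theorem 1.** For every $\varepsilon\in(0,1/4)$ there is a $Q_0$ such that the following holds for every fixed $Q\ge Q_0$ and all sufficiently large $n$. A deterministic polynomial-time algorithm outputs two interleavers of length $Qn$. Over every abelian group, the resulting RAA code has relative distance at least $1/2-\varepsilon$ and can be decoded from a $1/4-\varepsilon$ fraction of adversarial errors in time $O(n)$.

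Two accumulators are necessary, and $1/2$ is optimal for binary codes by the Plotkin bound.

### Shallow encoders

Let $\lambda_2(n)=\lceil\log n\rceil$. Let $\lambda_{d+2}(n)$ be the number of applications of $\lambda_d$ needed to bring $n$ down to at most $1$, so that $\lambda_4=\Theta(\log^*)$. Let $\alpha(n)$ be the least even $d$ with $\lambda_d(n)\le6$.

Gál, Hansen, Koucký, Pudlák and Viola [GHKPV] determined the number of wires needed to encode a good binary code with gates of unbounded fan-in. For fixed even $d\ge4$, it is $\Theta(n\lambda_d(n))$ at depths $d$ and $d+1$. Drucker and Li [DL] obtained $O(n)$ wires at depth $\alpha(n)$, and verified that linear size requires depth at least $\alpha(n)-2$. These upper bounds, and their extension in [Li], are non-explicit.

On the explicit side, Spielman [Spi] achieves $O(n)$ wires at depth $O(\log n)$. Chen and Tell [CT] achieve $n^{1+2^{-\Omega(d)}}$ wires at depth $d$, with subconstant rate. I know of no earlier explicit construction that meets the lower bound at any constant depth $d\ge2$.

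**Theorem 2.** For every $\varepsilon>0$ there are $\delta,C>0$ such that, for all sufficiently large $n$, there is a systematic linear code with $n$ message symbols and length at most $(1+\varepsilon)n$ that has the following properties over every abelian group.

1. It can be decoded from $\delta n$ errors in time $O(n)$.
2. For every even $d\ge4$, not necessarily constant, it has a depth-$d$ encoding circuit of addition gates with at most $Cn\lambda_d(n)$ wires. In particular, it has one with $O(n)$ wires and depth $\alpha(n)$.
3. It has a depth-2 encoding circuit with $n(\log n)^{O(1)}$ wires.

The code and the circuits are constructible in deterministic polynomial time.

**Limitations.** The constant $Q_0$ is very large, and small values such as $Q=3$ remain open. At depths 2 and 3, Theorem 2 is optimal only up to polylogarithmic factors. Our decoder says nothing about decoding *random* RAA codes.

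### The idea

Thorup [Tho] hashes the keys with a pairwise independent function and sums the values whose hash lies below a random threshold. He shows that a nonzero input gives a nonzero sum with constant probability. The sums just before and just after a nonzero key differ, so one of them is nonzero *whatever was accumulated earlier*. Pairwise independence makes both sums persist over many thresholds.

Listing these sums for all thresholds amounts to permuting and accumulating. So Thorup's sampler is an accumulator code of constant relative distance, though of polynomially small rate.

We first turn his argument into a decoder (§3), and then reduce the overhead to polylogarithmic (§4). The first accumulator pays for this overhead by compressing sparse vectors (§5).

Different sparsity levels need different compressions, and their encodings must be added together. Earlier work does this with random coefficients [GHKPV, DL]. We use Thorup's two-sided principle instead. Each local codeword is placed beside an equally long stretch of zeros, so an unknown offset from the other levels cannot hide it (§6).

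The division into sparsity ranges follows [GHKPV], and decoding by successive error reduction follows [Spi].

## 2. Conventions and tools

Write $[m]=\{0,\dots,m-1\}$. Logarithms are binary. Matrices have integer entries and act on vectors over $G$. The weight $\mathrm{wt}(x)$ is the number of nonzero entries of $x$, and the *density* is their fraction.

Decoders run on a RAM with unit-cost group operations and equality tests, using tables produced by the construction. A *majority* returns the strict majority value if there is one, and an arbitrary value otherwise. It can be computed in linear time [BM].

To *stretch* a matrix by $p$ is to replace each row by a *run* of $p$ copies. Let $\|M\|$ be the sum of the absolute values of the entries of $M$. If $M$ has rows $M_1,\dots,M_m$, its *variation* is
$$\mathrm{var}(M)=\sum_{i=1}^{m+1}\|M_i-M_{i-1}\|,\qquad M_0=M_{m+1}=0 .$$
This counts the signed inputs an accumulator needs to pass through the entries of $Mx$ and return to zero. Variation is unchanged by stretching, is subadditive under addition and stacking, and is at most $2\|M\|$.

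A matrix $M$ has *cost at most $K$* if:

- it has at most $K$ rows;
- $\mathrm{var}(M)\le K$;
- $M=M'M''$ for nonnegative integer matrices with $\|M'\|+\|M''\|\le K$.

We use three published constructions. Each runs in time polynomial in the number of vertices.

**(T1) Spectral expanders** [HLW, §§3, 8]. There is an integer $c_0$ such that, for every power of two $N$, there is a $2^{c_0}$-regular undirected multigraph on $N$ vertices whose nontrivial normalized eigenvalues have absolute value at most $1/4$. A random $t$-step walk stays inside a given set of density at most $1/2$ with probability at most $(3/4)^t$.

(To obtain every power of two, take a fixed power of the Margulis graph on $4^j$ vertices. Then either double its edges or tensor it with the all-ones $2\times2$ matrix.)

**(T2) Dispersers** [TUZ]. For $0\le k\le\beta$ there is a bipartite graph with $2^\beta$ left vertices, left degree $\mathrm{poly}(\beta)$, and at least $2^k/\mathrm{poly}(\beta)$ right vertices, in which any $2^k$ left vertices are together adjacent to at least $3/4$ of the right vertices.

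**(T3) Monotone expanders** [BY]. There is a $c_1>0$ such that, for all large $m$, there are $O(1)$ strictly increasing partial maps on $[m]$ under which the images of any set $X$ with $|X|\le m/2$ together cover at least $(1+c_1)|X|$ points.

We need (T3) only to raise the relative distance from a positive constant to $1/2-\varepsilon$.

## 3. Two decoding lemmas

The first is an algorithmic form of Thorup's argument.

**Lemma 1 (threshold sums).** For $\beta,s\ge1$ there is a $0/1$ matrix $T=T(\beta,s)$ with $2^\beta$ columns and $R=\mathrm{poly}(\beta s)$ rows, where $R$ is a power of two, with the following property. Suppose $e$ has weight at most $s$ and is supported in a known set $U$, and $\eta$ has density at most $2^{-9}$. Then $e$ can be recovered from $Te+\eta$ in time $(|U|+1)\,\mathrm{poly}(\beta s)$.

*Proof.* Round $s$ up to a power of two. Let $m$ be the least power of two with $m\ge64s\beta$, and identify $\mathbb F_m$ with $[m]$. Let $f_i$ be the polynomial of degree less than $\beta$ whose coefficients are the bits of $i$. Use the $m^3$ hash functions $h(i)=af_i(\xi)+a'$, where $a,a',\xi\in\mathbb F_m$, and define
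$$(Te)(h,t)=\sum_{i:\,h(i)\le t}e_i\qquad(t\in[m]).$$
Thus $R=m^4$. Each $h(i)$ is uniform. For $i\ne j$, the values $h(i)$ and $h(j)$ are independent given $\xi$, except for fewer than $\beta$ choices of $\xi$.

Suppose $\mathrm{wt}(e)\le w$, where $w\le s$ is a power of two. We find $\hat e$ supported in $U$ with $\mathrm{wt}(e-\hat e)\le w/2$. Subtracting $T\hat e$ and repeating for $w=s,s/2,\dots,1$ then proves the lemma.

Put $y=Te+\eta$ and $\ell=m/(64w)\ge\beta$. For $i\in U$, let $\hat e_i$ be the majority of the $m^3\ell$ votes
$$y(h,h(i)+u)-y(h,h(i)-1-u),$$
taken over all $h$ and all $u\in[\ell]$. A vote with an index out of range is $0$.

Suppose that $\hat e_i\ne e_i$ on a set $Z$ of $\lfloor w/2\rfloor+1$ keys. Let $J=Z\cup\mathrm{supp}(e)$, so $|J|\le2w$. Say that $h$ *isolates* $i\in Z$ if $\ell\le h(i)\le m-\ell$ and $|h(i)-h(j)|\ge2\ell$ for all $j\in J\setminus\{i\}$. Isolation fails with probability at most
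$$\frac{2\ell+(|J|-1)(4\ell+\beta)}m\le\frac{10w\ell}m<\frac14 .$$

At least half the votes for each $i\in Z$ are wrong. So at least a quarter are wrong and come from an isolating $h$. Without noise, such a vote would equal $e_i$, so it reads a corrupted position. By isolation, all these votes, over all $i\in Z$, read disjoint pairs of positions. Hence
$$\mathrm{wt}(\eta)>\frac w2\cdot\frac{m^3\ell}4=2^{-9}m^4,$$
a contradiction. ∎

Consider a family $V$ of sets of keys, called *buckets*. Call it a *$(k,\gamma)$-disperser* if every set of more than $k$ keys is disjoint from fewer than $\gamma|V|$ buckets. The next lemma uses the local-ratio step for vertex cover [BE].

**Lemma 2 (reconciling reports).** Let $V$ be a $(k,\gamma)$-disperser on $N$ keys, with each key in at most $D$ buckets, and let $z\in G^N$. Each bucket $v$ reports values for its keys, together with a confidence $\omega_v\in[0,1]$. Call $v$ *correct* if its report is $z|_v$. Suppose
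$$\sum_{v\text{ correct}}\omega_v-\sum_{v\text{ incorrect}}\omega_v\ge\gamma|V| .$$
Then we can compute $z$ up to $k$ errors in time $O(D^2N+|V|)$.

*Proof.* Go through each key and each pair of buckets that disagree on it. Subtract the smaller of their two current confidences from both. At least one of the two is incorrect, so the displayed difference never decreases.

At the end, the buckets with positive confidence agree with one another, and at least $\gamma|V|$ of them are correct. Output the values reported by the buckets with positive confidence, and $0$ elsewhere. The set of wrong keys is disjoint from at least $\gamma|V|$ buckets, so it has size at most $k$. ∎

In particular, when $\gamma=1/2$ and all confidences are $1$, it suffices that $3/4$ of the buckets be correct.

## 4. Codes of small variation

The next code has one component for each dyadic sparsity, as in the sampler of Naor and Naor [NN].

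**Lemma 3.** For $B=2^\beta\ge2$ there is an explicit matrix $C_B$ with $B$ columns and cost at most $B\,\mathrm{poly}(\beta)$. Its number of rows is a power of two and is at least $B$. Any $x$ can be recovered from $C_Bx+\eta$ in time $B\,\mathrm{poly}(\beta)$, provided $\eta$ has density at most $2^{-22}$.

*Proof.* **Buckets.** For each $j=0,\dots,\beta$ we need a $(2^{j-1},1/2)$-disperser $V_j$ on $[B]$. Its number of buckets $m_j$ should be a power of two with $2^j/\mathrm{poly}(\beta)\le m_j\le2^j$, and each key should lie in at most $D=\mathrm{poly}(\beta)$ buckets.

For $j=0$, use one bucket containing all keys. For $j\ge1$, take (T2) with $k=j-1$, and say it has $m$ right vertices. Let $m_j$ be the largest power of two that is at most $\min(m,2^j)$, and merge the right vertices modulo $m_j$. Each class contains more than $m/(2m_j)$ vertices. So a set that misses at most $m/4$ vertices misses fewer than $m_j/2$ classes.

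**Encoding.** Put $s=8D\max_j 2^j/m_j=\mathrm{poly}(\beta)$, and let $T=T(\beta,s)$ have $R$ rows. Let $F_jx$ be the concatenation of $T(x|_v)$ over $v\in V_j$, where $x|_v$ is extended by zeros. Then $\|F_j\|\le BDR$. Stretch $F_j$ by $B/m_j$ to get a matrix $\tilde F_j$ with $BR$ rows.

Let $T'$ consist of the first $\beta+1$ columns of $T(\beta,\beta+1)$, and say it has $R'$ rows. Define $C_B$ by stacking the $R'$ matrices
$$\sum_{j=0}^\beta T'_{a,j}\tilde F_j\qquad(a\in[R']).$$
It has $R'BR$ rows and variation at most $2R'(\beta+1)BDR$. Each output is a sum of at most $\beta+1$ entries of the vectors $F_jx$, which gives the required factorization.

**Decoding.** For each position $p\in[BR]$, the $R'$ outputs at that position are the $T'$-encoding of $((\tilde F_jx)_p)_j$. Decode them by Lemma 1. By Markov's inequality, this fails for at most a $2^{-13}$ fraction of the positions. Taking majorities over runs then gives every $F_jx$ with noise density at most $2^{-12}$.

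Start with $\hat x=0$, and process $j=\beta,\dots,0$. Assume that $e=x-\hat x$ has weight at most $2^j$. Subtract $F_j\hat x$ and apply Lemma 1 in every bucket of $V_j$.

At most $1/8$ of the buckets contain more than $s$ keys of $\mathrm{supp}(e)$. At most $1/8$ have noise density above $2^{-9}$. So at least $3/4$ report $e|_v$ correctly, and Lemma 2 lets us update $\hat x$ to have at most $2^{j-1}$ errors. After $j=0$ no errors remain. ∎

If approximate recovery is enough, the overhead depends only on the accuracy. We can also tolerate unknown offsets.

**Lemma 4.** There is an absolute integer $c\ge1$ such that, for every power of two $N\ge2$ and every integer $\kappa\ge2$, there is an explicit matrix $W=W(N,\kappa)$ with $N$ columns and the following properties.

1. Its cost is at most $N\kappa^c$. Its number of rows is a power of two and is at least $N$.
2. Its rows are divided into consecutive *windows* of equal length at most $2^{c\kappa}$. Each column has at most $2^{c\kappa}$ nonzero entries.
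3. Suppose $u$ is constant on each window and $\eta$ has density at most $2^{-25}$. From $Wz+u+\eta$ we can compute $z$ up to $2^{-\kappa}N$ errors in time $O(N\kappa^c)$.

*Proof.* Put $t=3\kappa$. If $N\le2^{c_0t}$, use one bucket containing all keys, and put $B=N$.

Otherwise, identify the keys with the $t$-step walks in the graph (T1) on $N/2^{c_0t}$ vertices. Each vertex defines a bucket, consisting of the walks that visit it. Let $B$ be the least power of two that is at least $(t+1)2^{c_0t}$; this bounds the size of every bucket. A set of walks that misses at least half the buckets has size at most $(3/4)^tN\le2^{-\kappa}N$.

In both cases we have a $(2^{-\kappa}N,1/2)$-disperser $V$. Each key lies in at most $t+1$ buckets, $\log B=O(\kappa)$, and $N\le|V|B\le2(t+1)N$.

The window of bucket $v$ consists of $C_B(z|_v)$, with $z|_v$ padded to length $B$, followed by equally many zeros. Properties 1 and 2 follow from Lemma 3.

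For property 3, at least $3/4$ of the windows have noise density at most $2^{-23}$. In such a window, each half has noise density at most $2^{-22}$. The majority of the second half is therefore the offset. Subtract it from the first half and recover $z|_v$ by Lemma 3. Then apply Lemma 2. ∎

## 5. Compressing by interval sums

Let $n$ and $L\le n$ be powers of two. An ordering of $[n]$ divides it into $n/L$ consecutive *$L$-blocks*. We need a constant number of orderings whose blocks form lossless expanders at every scale up to an arbitrary fixed power of $\log n$.

Step 2 below adapts the local-to-global constructions of [Gol, CRT]. Here it matters that the exponent relating the gadget size to the block length does not depend on the loss $\epsilon$.

**Lemma 5.** For every integer $b\ge1$ there are a power of two $q\ge4$ and a constant $\rho\in(0,1)$ such that the following holds. For every sufficiently large power of two $n$, we can construct $q$ orderings of $[n]$ in polynomial time. For every power of two $L\le2(\log n)^b$, every set $S$ with $|S|\le9\rho n/L^4$ meets at least $\frac{15}{16}q|S|$ of their $qn/L$ blocks of length $L$.

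*Proof.* The case $L=1$ is trivial. Put $t=5c_0b$ and $\epsilon=1/(16t)$. Fix a power of two $k\ge12/\epsilon$, and put
$$\rho_0=2^{-k},\qquad \rho_1=\frac{\epsilon\rho_0^2}{6k^2}.$$
Let $\Lambda$ be the largest power of two with $\Lambda^{2c_0}\le\sqrt{\log n}$. Put $D=\Lambda^{c_0}$ and $B=D^2$.

**Step 1: a small gadget.** We claim that there are $k$ orderings of $[B]$ such that, for every power of two $L\in[2,B]$, every set of size $s\le\rho_0B/L^2$ meets at least $(k-4)s\ge(1-\epsilon/3)ks$ of their $L$-blocks.

Choose the orderings at random, and expose the $ks$ positions of a fixed set one at a time. If $i<s$ positions are already exposed in an ordering, the next one lands in an occupied block with probability at most $i(L-1)/(B-i)\le sL/B$. So the probability that some set of size $s$ has at least $4s$ such repeats is at most
$$\left(\frac{\mathrm eB}s\right)^s2^{ks}\left(\frac{sL}B\right)^{4s}=\left(\mathrm e\,2^k(s/B)^3L^4\right)^s\le L^{-2s}.$$
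The sum over $s\ge1$ and $L=2,4,8,\dots$ is less than $1$, which proves the claim. Exhaustive search finds the orderings in time $2^{O(B\log B)}=n^{o(1)}$.

**Step 2: scales up to $\Lambda$.** Let $N\in[B,n]$ be a power of two. We build $k^2$ orderings of $[N]$ such that, for every power of two $L\le\Lambda$, every set $S$ of density $\sigma\le\rho_1/L^4$ meets on average at least $(1-\epsilon)|S|$ of the $L$-blocks of an ordering.

Take the $(\log\Lambda)$-th power of the graph (T1) on $N/B$ vertices. It has degree $D$, and its nontrivial eigenvalues have absolute value at most $\Lambda^{-2}$. Identify $[N]$ with the triples $(v,a,a')$, where $v$ is a vertex and $a,a'\in\mathbb F_D$.

Fix distinct $\xi_1,\dots,\xi_k\in\mathbb F_D$. Let $\pi_j(v,a,a')$ be the neighbor of $v$ with label $a+\xi_ja'$. Every fiber of $\pi_j$ has size $B$. For $j\ne j'$ and a uniform triple, $\pi_j$ and $\pi_{j'}$ are independent neighbors of a uniform vertex.

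For each $j$ and each gadget ordering, list the fibers of $\pi_j$ consecutively, arranging each fiber by that gadget ordering. These are the $k^2$ orderings.

Put $\theta=\rho_0/L^2$, and call a fiber *heavy* if it contains more than $\theta B$ elements of $S$. For each $j$, at most a $\sigma/\theta$ fraction of the fibers are heavy. Apply the expander mixing lemma to the square of the graph. For $j\ne j'$, the fraction of triples that lie in heavy fibers of both $\pi_j$ and $\pi_{j'}$ is at most $(\sigma/\theta)^2+\Lambda^{-4}\sigma/\theta$.

So the fraction of $S$ that lies in two or more heavy fibers is at most
$$k^2\left(\frac\sigma{\theta^2}+\frac{\Lambda^{-4}}\theta\right)\le k^2\left(\frac{\rho_1}{\rho_0^2}+\frac1{\rho_0\Lambda^2}\right)\le\frac\epsilon3$$
for large $n$. Every other element of $S$ lies in at least $k-1$ fibers that are not heavy. Applying Step 1 in those fibers, the average number of blocks met is at least $(1-\epsilon/3)^2(1-1/k)|S|\ge(1-\epsilon)|S|$.

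**Step 3: composition.** Suppose a family of orderings of $[n]$ has the property in Step 2 for all $L\le\Lambda^i$, with loss $i\epsilon$ in place of $\epsilon$. Rearrange the $\Lambda^i$-blocks of each ordering by each of the Step 2 orderings for $N=n/\Lambda^i$.

Blocks of length at most $\Lambda^i$ are preserved. Now let $L=\Lambda^iL'$ with $L'\le\Lambda$, and let $|S|\le\rho_1n/L^4$. In each old ordering, $S$ meets at most $|S|\le\rho_1N/L'^4$ blocks of length $\Lambda^i$, so Step 2 applies to that set of blocks. The average number of $L$-blocks met is thus at least $(1-\epsilon)(1-i\epsilon)|S|\ge(1-(i+1)\epsilon)|S|$.

After $t$ rounds we have $q=k^{2t}$ orderings and loss $1/16$. For large $n$,
$$\Lambda^t\ge2^{-t}(\log n)^{5b/4}\ge2(\log n)^b .$$
Take $\rho=\rho_1/9$. ∎

Let $H_Lx$ be the vector of the $qn/L$ sums of $x$ over these $L$-blocks. It can be decoded by the usual flipping method [SS, Spi].

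**Lemma 6.** Let $L$ be as in Lemma 5, and suppose $\mathrm{wt}(e),\mathrm{wt}(\eta)\le w\le\rho n/L^4$. From $H_Le+\eta$ we can compute $\hat e$ with $\mathrm{wt}(\hat e)\le8w$ and $\mathrm{wt}(e-\hat e)\le\mathrm{wt}(\eta)$, in time $O(n/L+wL)$.

*Proof.* Start with $\hat e=0$. As long as changing one coordinate of $\hat e$ lowers the weight of the residual $H_L(e-\hat e)+\eta$ by at least $q/4$, make such a change. The residual initially has weight at most $(q+1)w$, so there are at most $8w$ changes.

At the end, $S=\mathrm{supp}(e-\hat e)$ has size at most $9w$. By Lemma 5, at least $\frac78q|S|$ blocks contain exactly one element of $S$. At most $\mathrm{wt}(\eta)$ of these blocks are corrupted.

No element of $S$ lies in $\frac58q$ or more of the uncorrupted ones, since correcting it would lower the residual weight by at least $q/4$. Hence $\frac78q|S|-\mathrm{wt}(\eta)\le\frac58q|S|$. As $q\ge4$, this gives $|S|\le\mathrm{wt}(\eta)$.

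For the running time, initially examine only the coordinates in blocks with nonzero residual. After a change, re-examine the at most $qL$ affected coordinates. Each examination tries at most $q$ values. ∎

## 6. The core code

Fix a power of two $r\ge1$. First let $n$ be a large power of two, and put $P=n/r$. We construct a systematic code of length $n+2P$.

### Construction

Apply Lemma 5 with $b=4c$, where $c$ comes from Lemma 4. This fixes $q$ and $\rho$. Then choose a constant $L_*$ that is sufficiently large in terms of $c,q,\rho,r$.

Put $L_0=n$, and let $L_{i+1}$ be the least power of two that is at least $(\log L_i)^b$. Stop at the last term $L_I$ before the sequence drops below $L_*$. Then
$$L_0>L_1>\dots>L_I\ge L_*,\qquad L_1\le2(\log n)^b,\qquad L_I<2^{L_*}.$$
Put $w_i=\rho n/L_i^4$. Thus $w_0<1$ and $w_I=\Omega(n)$.

For each *level* $i=1,\dots,I$, put
$$H_i=H_{L_i},\qquad\kappa_i=5\log L_{i-1},\qquad W_i=W(qn/L_i,\kappa_i).$$
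Let $Y_i$ be $W_iH_i$ stretched to $P$ rows, and let $p_i$ be the stretch factor. For large $L_*$ we have four facts.

**(a)** The cost of $W_i$ is at most $(qn/L_i)\kappa_i^c\le n/\sqrt{L_i}$, because $\kappa_i^c\le5^cL_i^{1/4}$. Since $W_i$ has at least $qn/L_i$ rows, $p_i$ is a power of two with $\sqrt{L_i}/r\le p_i\le L_i$.

**(b)** The decoder for $W_i$ leaves at most $L_{i-1}^{-5}\,qn/L_i\le w_{i-1}$ errors.

**(c)** The length of a stretched window of $Y_i$, and the number of nonzero entries in a column of $Y_i$, are both at most $qL_{i-1}^{5c}L_i\le L_{i-1}^{5c+2}$.

**(d)** For $3\le i\le I$, we have $L_{i-1}^{5c+2}\le p_{i-2}$ and $L_i\le\log p_{i-2}$. Indeed, $p_{i-2}\ge\sqrt{L_{i-2}}/r$, while $L_{i-1}\le2(\log L_{i-2})^b$ and $L_i\le2(\log L_{i-1})^b$.

The $L_i$ are distinct powers of two, so $\sum_iL_i^{-1/2}=O(1)$.

The code is
$$Ex=\Big(x,\ \sum_{i\text{ odd}}Y_ix,\ \sum_{i\text{ even}}Y_ix\Big).$$

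### Decoding

**Proposition 7.** The code $E$ can be decoded from $\min(w_I,2^{-27}P)=\Omega(n)$ errors in time $O(n)$.

*Proof.* We compute estimates $\hat x_I,\dots,\hat x_0$ with $\mathrm{wt}(x-\hat x_i)\le w_i$. Then $\hat x_0=x$. Let $\hat x_I$ be the received systematic part.

At stage $i$, the estimates $\hat x_I,\dots,\hat x_i$ are known. Let $y$ be the received part that contains level $i$. In the sums below, $j$ ranges over levels with the same parity as $i$. Define
$$v_i=y-\sum_{j>i}Y_j\hat x_{j-2}.$$
Then
$$v_i=Y_ix+\sum_{j<i}Y_jx+\zeta,$$
where $\zeta$ is the channel noise plus $\sum_{j>i}Y_j(x-\hat x_{j-2})$. By (a), (c) and (d), for large $L_*$,
$$\mathrm{wt}(\zeta)\le2^{-27}P+\sum_{j>i}w_{j-2}L_{j-2}\le2^{-27}P+\frac{2n}{L_*^3}\le2^{-26}P.$$

For $j<i$, the vector $Y_jx$ is constant on aligned runs of length $p_j$. By (c) and (d), these runs are at least as long as the stretched windows of level $i$. All the lengths are powers of two, so $\sum_{j<i}Y_jx$ is constant on each such window.

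Take the majority of $v_i$ on each run of length $p_i$. The result is $W_i(H_ix)+u+\eta$, where $u$ is constant on windows and $\eta$ has density at most $2^{-25}$. By Lemma 4 and (b), we recover $H_ix$ up to $w_{i-1}$ errors.

Subtract $H_i\hat x_i$ and apply Lemma 6 with $e=x-\hat x_i$ and $w=w_i$. Then $\hat x_{i-1}=\hat x_i+\hat e$ has at most $w_{i-1}$ errors, as required.

**Running time.** At stage $i$, Lemmas 4 and 6 take time $O(n/\sqrt{L_i})$. We must supply their inputs without spending $\Theta(n)$ time at every stage. The first two stages are carried out directly, in time $O(n)$.

Keep one current estimate $\hat x$, together with $H_j\hat x$ for the three most recent levels. Each changed coordinate costs $O(1)$. The blocks are nested, so $H_i\hat x$ is obtained from $H_{i+1}\hat x$ in time $O(n/L_{i+1})$.

For the majorities, keep a Boyer–Moore summary [BM] of each run. This is a pair $(g,\mu)$ such that the entries of the run can be split into $\mu$ copies of $g$ and pairs of unequal elements. If the run has a strict majority, it is $g$. In constant time we can merge the summaries of two runs, or update a summary when a constant is added to its run.

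Now $v_i=v_{i+2}-Y_{i+2}\hat x_i$. The subtracted vector is constant on runs of length $p_{i+2}$, and its values $W_{i+2}H_{i+2}\hat x_i$ can be computed in time $O(n/\sqrt{L_{i+2}})$ by (a). Update the summaries of $v_{i+2}$ and merge them into runs of length $p_i$, within the same time bound. Summing over the stages gives $O(n)$. ∎

If $n$ is not a power of two, pad the message with zeros to the next power of two and omit the padding from the systematic part. The length is then at most $(1+4/r)n$. Taking $r\ge4/\varepsilon$ proves part 1 of Theorem 2.

## 7. Shallow circuits: proof of Theorem 2

Call a set $\mathcal L$ of powers of two *sparse* if $2^L\le L'$ whenever $L<L'$ belong to $\mathcal L$. If $\mathcal L$ is sparse and $B$ is a power of two, then $\{L/B:L\in\mathcal L,\ L\ge B\}$ is sparse too, because $2^{Bu}/B\ge2^u$ for $u\ge1$.

The next lemma is a version of the standard inverse-Ackermann recursion [DDPW, DL].

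**Lemma 8.** Let $m$ be a power of two, let $t,k\ge1$ be integers, and let $\mathcal L\subseteq[1,\min(m,t)]$ be sparse. The $L$-block sums of a sequence of length $m$, for all $L\in\mathcal L$, can be computed in depth $k$ with at most $4m(\lambda_{2k+2}(t)+1)$ wires.

*Proof.* A sparse subset of $[1,t]$ has at most $\lambda_4(t)+1$ elements. For $k=1$, compute the sums for each block length directly, with $m$ wires.

For $k\ge2$, put $t_0=t$ and $t_{j+1}=\lambda_{2k}(t_j)$. The ranges $(t_{j+1},t_j]$ with $0\le j<\lambda_{2k+2}(t)$ cover $[2,t]$. We spend at most $4m$ wires on each range.

Let $B$ be the least power of two with $B\ge2(t_{j+1}+1)$. Only one power of two lies strictly between $t_{j+1}$ and $B$. Handle it directly, with $m$ wires.

If the range contains larger members of $\mathcal L$, compute the $B$-block sums with $m$ wires. Apply the induction hypothesis to these sums, with the block lengths divided by $B$. This takes depth $k-1$ and at most $4(m/B)(t_{j+1}+1)\le2m$ wires.

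Finally, $L=1$ needs at most $m$ more wires. ∎

Let $d=2k+2$. By (a) and (d), each of the sets $\{L_i\}$ and $\{p_i\}$ is sparse when $i$ is restricted to one parity. We compute $E$ in three parts.

1. Compute all the $H_ix$. Apply Lemma 8 to each of the $q$ orderings and each parity. This takes depth $k$ and $O(n\lambda_d(n))$ wires.
2. Apply all the $W_i$. By (a), this takes depth $2$ and $O(n)$ wires.
3. Stretch the results and add them within each parity. This map is the transpose of the map that computes all $p_i$-block sums of that parity. Reversing the wires in Lemma 8 computes it in depth $k$ with $O(n\lambda_d(n))$ wires.

The constants do not depend on $d$. This proves part 2.

For part 3, use the factorization $W_i=W_i'W_i''$. Put $W_i''H_i$ in the first layer and the stretched $W_i'$ in the second. Level $i$ needs at most $L_i(\|W_i'\|+\|W_i''\|)\le n\sqrt{L_i}$ wires. The total is $O(n\sqrt{L_1})=n(\log n)^{O(1)}$. ∎

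## 8. The interleavers: proof of Theorem 1

Take the core code with $r=1$. It has length $m=\Theta(n)$ and corrects $\delta n$ errors, for an absolute constant $\delta>0$. Until we reach the decoder, all implied constants are independent of $Q$.

List the message in each of the $q$ orderings in turn, omitting any padding. Let $s=(s_1,\dots,s_{qn})$ be the prefix sums of this list, and put $s_0=0$. Every message symbol and every entry of every $H_ix$ is a difference of two prefix sums. Substituting these differences at most doubles the variation. So by (a),
$$Ex=Ms\qquad\text{with}\qquad\mathrm{var}(M)=O(n).$$

### Amplification with small variation

We use the distance amplification of [ABNNR]. A monotone expander keeps the variation small.

Take the maps (T3) on $[m]$, together with their inverses and the identity. They define an undirected graph. In it, the neighborhood of any set of constant density covers more than half the vertices after a constant number of steps. So there is a constant $t$ such that any set of more than $\delta n$ points is within distance $t$ of any set of at least $\varepsilon m$ points.

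Let $\Psi$ consist of all compositions of $t$ of these maps. For $p\in[m]$, let bucket $p$ consist of the defined values $\psi(p)$, for $\psi\in\Psi$. These buckets form a $(\delta n,\varepsilon)$-disperser, and each key lies in at most $|\Psi|=O(1)$ of them.

Extend each $\psi$ to a nondecreasing total map on $[m]$. For $a\in\{0,1\}^\Psi$ and $p\in[m]$, put
$$z(a,p)=\sum_{\psi\in\Psi}a_\psi\,(Ex)_{\psi(p)} .$$
List these $m'=2^{|\Psi|}m$ values with $a$ as the outer index and $p$ as the inner index.

Selecting rows along a nondecreasing map cannot increase variation. Hence $z=M's$, where
$$\mathrm{var}(M')\le2^{|\Psi|}|\Psi|\,\mathrm{var}(M)\le C_1n$$
for an integer constant $C_1$. In other words, the successive increments of $z$, starting from $0$, are signed sums of the $s_i$ with at most $C_1n$ terms in total. Let $\mu_i$ be the number of terms that use $s_i$.

Put
$$C_2=q+2C_1+4\cdot2^{|\Psi|},\qquad K=\left\lfloor\frac{(Q-C_2)n}{4m'}\right\rfloor,$$
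and let $j(p,k)=(pK+k)\bmod n$ for $p\in[m]$ and $k\in[K]$.

### The first interleaver

Feed the first accumulator the following sequence.

1. For each $(a,p,k)$, feed $x_j,-x_j,x_j,-x_j$ with $j=j(p,k)$. The outputs are $x_j,0,x_j,0$.
2. Feed the $q$ orderings of the message. After the $i$-th symbol, insert $\mu_i$ pairs $x_j,-x_j$, with $j$ cycling through $[n]$ over the whole step. Each pair produces a fresh output equal to $s_i$.
3. Feed all unused copies of the message symbols.

Steps 1 and 2 use each message symbol at most
$$4\cdot2^{|\Psi|}\lceil mK/n\rceil+q+2C_1\le4m'K/n+C_2\le Q$$
times. So this sequence is a signed permutation of the $Q$-fold repetition.

### The second interleaver

Process the pairs $(a,p)$ in order. First feed the signed copies of the $s_i$ that bring the second accumulator to $z(a,p)$. Then, for each $k\in[K]$, feed the four outputs that step 1 produced for $(a,p,k)$, arranged as $x_j,-x_j,0,0$. The accumulator outputs
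$$z(a,p)+x_j,\quad z(a,p),\quad z(a,p),\quad z(a,p).$$
At the end, feed all unused outputs of the first accumulator. Each of its outputs is used exactly once, so this too is a signed permutation.

Call the displayed outputs the *main positions*. They can be indexed by $(p,a,l)$ with $l\in[4K]$, and their values have the form
$$z(a,p)+g_{p,l},$$
where the offset $g_{p,l}$ does not depend on $a$. There are $4Km'=Qn-O(n)$ main positions. Choose $Q_0$ so that, for $Q\ge Q_0$, they make up at least a $1-\varepsilon$ fraction of the codeword.

### Distance

For $u\in G^\Psi$, let $\mathcal C(u)$ be the set of arrays $\big(\sum_\psi a_\psi u_\psi+g_l\big)_{a,l}$ with arbitrary offsets $g_l$. The main positions with index $p$ form an array in $\mathcal C(u^p)$, where $u^p_\psi=(Ex)_{\psi(p)}$.

Fix $\psi$, and pair up the positions that differ only in $a_\psi$. In any array of $\mathcal C(u)$, the two entries of each pair differ by $u_\psi$, whatever the offsets are. Therefore $\mathcal C(u)$ and $\mathcal C(u')$ are at relative distance at least $1/2$ whenever $u\ne u'$.

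If $x\ne0$, then $\mathrm{wt}(Ex)>\delta n$. By the disperser property, $u^p\ne0$ for more than a $1-\varepsilon$ fraction of the indices $p$. Since $0\in\mathcal C(0)$, the codeword has density at least $(1-\varepsilon)^2/2\ge1/2-\varepsilon$.

### Decoding

We use confidences as in generalized minimum distance decoding [For]. Suppose that at most a $1/4-\varepsilon$ fraction of the codeword is corrupted. Let $\nu_p$ be the error fraction in array $p$. The average of the $\nu_p$ is at most
$$\frac{1/4-\varepsilon}{1-\varepsilon}\le\frac{1-\varepsilon}4 .$$

For each $p$ and $\psi$, let $\hat u^p_\psi$ be the majority of the received pair differences. If $\nu_p<1/4$, then fewer than half the pairs are corrupted, so $\hat u^p=u^p$.

Let $d_p$ be the relative distance from the received array to $\mathcal C(\hat u^p)$. We compute it by choosing the most frequent offset for each $l$. Put $\omega_p=\max(0,1-4d_p)$. There are two cases.

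- If $\hat u^p=u^p$, then $d_p\le\nu_p$, so $\omega_p\ge1-4\nu_p$.
- If $\hat u^p\ne u^p$, then $\nu_p\ge1/4$ and $\nu_p\ge1/2-d_p$, so $-\omega_p\ge1-4\nu_p$.

For each of its keys, bucket $p$ reports $\hat u^p_\psi$, where $\psi$ is the first map taking $p$ to that key. The report is correct whenever $\hat u^p=u^p$. Hence
$$\sum_{p\text{ correct}}\omega_p-\sum_{p\text{ incorrect}}\omega_p\ge\sum_p(1-4\nu_p)\ge\varepsilon m .$$

Lemma 2 recovers $Ex$ up to $\delta n$ errors, and Proposition 7 then recovers $x$. Each array has constant size, so the total time is $O(n)$.

Finally, the construction uses only (T1)–(T3), arithmetic in fields of polylogarithmic size, the $n^{o(1)}$-time search in Lemma 5, and operations on matrices of polynomial size. It therefore runs in deterministic polynomial time. ∎
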